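\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defin}{Definition}

\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\Ac{\mathcal{A}}
\def\Rc{\mathcal{R}}
\def\Pc{\mathcal{P}}
\def\s{\sigma}
\def\z{\zeta}
\def\l{\lambda}
\def\w{\omega}
\def\e{\varepsilon}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}

\title[Hodge--Riemann relations for convex multisections]
{Hodge--Riemann relations for tropical vector bundles and convex multisections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A multivalued piecewise linear function on a projective simplicial fan has Chern classes, and
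hence a projective bundle ring. We prove that this ring satisfies the hard Lefschetz theorem and
the Hodge--Riemann relations whenever the function is strictly convex across every wall.
In particular, this holds for every ample tropical vector bundle. No realizability, global
generation or rationality is assumed. The proof is elementary and rests on a sharp estimate for
the non-abelian Toda equation.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a smooth projective toric variety, and let $E$ be a toric vector bundle of rank $r$
on $X$. The Chow ring of the projectivization $\P(E)$ is
$$R=A^*(X)[\z]/(\z^r-c_1\z^{r-1}+\ldots+(-1)^rc_r). \eqno(1)$$
Over the complex numbers, Hodge theory shows that $R$ satisfies the hard Lefschetz theorem and
the Hodge--Riemann relations with respect to $\z$ as soon as $E$ is ample.

Both the ring and the hypothesis have a polyhedral description. The weights of $E$ at the fixed
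points form an $r$-valued piecewise linear function on the fan of $X$, which determines the
classes $c_i$ \cite{P}. We call such a function a {\em multisection}. Ampleness can be checked
on invariant curves \cite{HMP}, and it forces the branches of the multisection to be strictly
convex across the walls of the fan.

Many multisections do not come from complex vector bundles. Toric vector bundles in positive
characteristic need not lift to characteristic zero. The tropical vector bundles of
Kaveh--Manon \cite{KM} and Khan--Maclagan \cite{KhM} replace the fiber of $E$ by a matroid,
which need not be realizable over any field. This raises the problem of proving the
Hodge--Riemann relations for the rings (1) without a complex variety behind them.

For $r=1$, the answer is McMullen's theorem on simple polytopes \cite{McM}, see also \cite{Ti}.
For higher rank, the closest earlier work is that of Larson and Partida \cite{LP}. They prove
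the hard Lefschetz theorem and the Hodge--Riemann relations for combinatorial rings modelled on
projectivizations of {\em globally generated} bundles. They also point out that Grothendieck's
standard conjecture of Hodge type is open for projectivized toric vector bundles in positive
characteristic, and verify cases of it.

In this paper, we show that convexity across the walls is enough (Section \ref{s.main},
Theorem \ref{t.main}). The theorem covers all ample classes and all fiber products of projective
bundles. It also covers multisections that come from no tropical vector bundle at all
(Section \ref{s.def}). We do need the fan to be complete, so Bergman fans are not treated as
bases.

The proof embeds the Lefschetz forms in a one-parameter family of forms given by equivariant
localization. For large values of the parameter, their signatures can be read off from
convexity. As long as the signatures are correct, the family solves the non-abelian Toda
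equation, and an Ahlfors-type estimate prevents it from degenerating (Section \ref{s.Toda}).
Applications to algebraic cycles and to Chern numbers are given in
Section \ref{s.applications}.

\section{Reminder on fans and piecewise polynomial functions}\label{s.reminder}
Let $A=A^0\oplus\ldots\oplus A^d$ be a finite-dimensional graded commutative $\R$-algebra with a
functional $\int:A^d\to\R$ that defines a perfect pairing. We extend $\int$ by zero to the other
degrees.

\begin{defin}
An element $L\in A^1$ has the {\em Hodge--Riemann property} if for all $k\le d/2$ the map
$L^{d-2k}:A^k\to A^{d-k}$ is bijective, and $(-1)^k\int L^{d-2k}a^2>0$ for every nonzero
$a\in A^k$ such that $L^{d-2k+1}a=0$.
\end{defin}

Let $N$ be a finite-dimensional real vector space, $M$ its dual, and $S=\Sym(M)$. By a
{\em fan} $\Sigma$ we always mean the preimage in $N$ of the normal fan of a simple
$n$-dimensional polytope, this normal fan lying in a quotient $N/N_0$. Rays and walls of $\Sigma$
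are the preimages of cones of dimension $1$ and $n-1$. The case $N_0\ne0$ is only needed for an
induction. The letter $\s$ always denotes a maximal cone.

Let $\Pc$ be the graded ring of continuous functions $f$ on $N$ that agree with a polynomial
$f_\s\in S$ on every $\s$. For a ray $\rho$, choose a piecewise linear function $x_\rho$ that is
positive on $\rho\setminus N_0$ and vanishes on the other rays. Fix a strictly convex function
$$\w=\sum_\rho a_\rho x_\rho,\qquad a_\rho>0,$$
and a Lebesgue measure on $N/N_0$. Let $e_\s$ be the product of the linear forms
$(x_\rho)_\s$, $\rho\subset\s$, divided by the absolute value of their determinant. If
$\xi\in N$ lies in the span of no wall, put
$$\ind\s=\#\{\rho\subset\s\ |\ (x_\rho)_\s(\xi)<0\}.$$
Thus $e_\s(\xi)$ has the sign $(-1)^{\ind\s}$.

We use the following known facts, see \cite{B} and \cite{McM}.
\begin{itemize}
\item[(F1)] The $S$-algebra $\Pc$ is generated by the $x_\rho$, and is free as an $S$-module.
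The polytope ring $A=\Pc/M\Pc$ has the Hilbert series $\sum_\s z^{\ind\s}$.
\item[(F2)] For $f\in\Pc$, the sum $\int_\Sigma f=\sum_\s f_\s/e_\s$ lies in $S$. The induced
functional on $A^n$ defines a perfect pairing on $A$.
\item[(F3)] The class of $\w$ in $A^1$ has the Hodge--Riemann property.
\end{itemize}

The {\em star} $\Sigma_\rho$ of a ray $\rho$ is the fan with the maximal cones $\s+\R\rho$ for
$\s\supset\rho$. Keeping only the polynomials $f_\s$ with $\s\supset\rho$ defines a restriction
map $f\mapsto f|_\rho$ to the ring of $\Sigma_\rho$. It is surjective by (F1). For a suitable
choice of the measure we have
$$\int_\Sigma x_\rho f=\int_{\Sigma_\rho}f|_\rho. \eqno(2)$$

\section{Definition of convex multisections}\label{s.def}
\begin{defin}
A {\em multisection} $u$ of rank $r$ assigns to every $\s$ a multiset
$u(\s)=\{u_{\s,1},\ldots,u_{\s,r}\}\subset M$, so that $u(\s)$ and $u(\s')$ restrict to the same
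multiset of functions on $\s\cap\s'$.
\end{defin}

The elementary symmetric functions of $u$ are elements $c_1(u),\ldots,c_r(u)$ of $\Pc$, called
the {\em Chern classes}. Suppose that $\s\cap\s'$ is a wall, and that $\l\in M$ vanishes on it
and is positive inside $\s$. The two multisets can be numbered, possibly in several ways, so that
$$u_{\s,i}-u_{\s',i}=\beta_i\l,\qquad \beta_i\in\R.$$
We call the numbers $\beta_i$ the {\em bends}.

\begin{defin}
A multisection is {\em strictly convex} (respectively, {\em convex}) if every wall admits a
numbering with positive (respectively, nonnegative) bends. A collection $(u^1,\ldots,u^s)$ of
multisections is {\em strictly convex} if every wall admits numberings whose bends satisfy
$\beta^1_{i_1}+\ldots+\beta^s_{i_s}>0$ for all $i_1,\ldots,i_s$.
\end{defin}

For a collection of multisections of ranks $r_1,\ldots,r_s$, let
$\chi^a(\z_a)=\prod_i(\z_a-u^a_i)\in\Pc[\z_a]$, and put
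$$\Rc=\Pc[\z_1,\ldots,\z_s]/(\chi^1,\ldots,\chi^s),\qquad R=\Rc/M\Rc,\qquad
d=n+\sum_a(r_a-1).$$
We call $R$ the {\em projective bundle ring}. The monomials $\z^j=\prod_a\z_a^{j_a}$ with
$0\le j_a<r_a$ form a basis of $\Rc$ over $\Pc$. Let $\pi_*f$ be the coefficient of the top
monomial in $f$, and put $\int f=\int_\Sigma\pi_*f$. This functional has degree $-d$. It induces
a perfect pairing on $R$, by (F2) and because the matrix $\pi_*(\z^{j+j'})$ is triangular with
ones on the antidiagonal.

\subsection{Toric and tropical vector bundles}\label{ss.bundles}
The weights of a toric vector bundle $E$ over any algebraically closed field form a
multisection. We choose signs so that ample line bundles give convex functions. Then $R$ is the
real Chow ring (1) of the bundle $\P(E)$ of one-dimensional quotients. The restriction of $E$ to
an invariant curve splits equivariantly into line bundles \cite[Section 5]{HMP}. The splitting
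gives a numbering at the corresponding wall, whose bends are the degrees of the summands up to a
positive factor. So an ample bundle has a strictly convex multisection.

A tropical vector bundle has a multisection and Chern classes in the same way \cite{KM}. By an
ample tropical vector bundle we mean one whose restriction to every invariant curve is
equivalent to a sum of line bundles of positive degrees. Again, its multisection is strictly
convex.

\subsection{A multisection without a bundle}
\begin{example}[cf. \cite{To}]\label{e.twisted}
Let $\Sigma$ be the fan of $\P^2$, with generators $v_0+v_1+v_2=0$, and let $x_i(v_i)=1$.
Consider the two-valued function $\pm g$ equal to
$$\pm(x_1+x_2),\qquad \pm(x_2+x_0),\qquad \pm(x_0-x_1)$$
on the three cones. Following one branch twice around the origin, we meet the values
$1,1,1,-1,-1,-1$ at the generators. The bends are the sums of three consecutive values, that is,
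$\pm1$ and $\pm3$. Hence $u=bx_1\pm g$ is strictly convex exactly when $b>3$.

A toric or tropical bundle with this multisection would attach to each ray $v_i$ a line, or a
flat of rank one, $\ell_i$. The first two cones force $\ell_1=\ell_2=\ell_0$, while the third
forces $\ell_0\ne\ell_1$. So there is no such bundle.
\end{example}

\section{Polarizing forms and the Toda equation}\label{s.Toda}
Let $0=F_{-1}\subset F_0\subset\ldots\subset F_d=\Ac$ be a filtered finite-dimensional real
vector space, and put $b_k=\dim F_k/F_{k-1}$.

\begin{defin}
A symmetric bilinear form $B$ on $\Ac$ is {\em polarizing} if it is nondegenerate on every
$F_k$, and $(-1)^kB$ is positive definite on $V_k=F_k\cap F_{k-1}^\perp$.
\end{defin}

Equivalently, $B|_{F_k}$ is nondegenerate of signature $\sum_{j\le k}(-1)^jb_j$ for every $k$.
So the condition is open, and a limit of polarizing forms is polarizing provided that it is
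nondegenerate on every $F_k$. Orthogonal sums and tensor products of polarizing forms are
polarizing. The property is also preserved if we shift the filtration by $i$ and multiply the
form by $(-1)^i$.

We often use the following test. Take a basis of $\Ac$ that contains a basis of each $F_k$.
Suppose that, after rescaling the basis vectors, the Gram matrices of a family of forms converge
to that of a polarizing form. Then the forms of the family are eventually polarizing.

\begin{lemma}\label{l.fiber}
Let $\chi\in\R[\z]$ be monic of degree $r$ with only real roots, and let $t>0$. Filter
$\R[\z]/(\chi)$ by the degree. Then the form
$$(f,g)\mapsto\sum\Res\frac{e^{t\z}fg}{\chi}\,d\z$$
is polarizing.
\end{lemma}
\begin{proof}
For $t=0$, the orthogonal complement of $F_k$ is $F_{r-2-k}$. So if $f\ne0$ lies in the radical
of our form on $F_k$, then $e^{t\z}f\equiv g$ modulo $\chi$ for a polynomial $g$ of degree at
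most $r-2-k$. The function $e^{t\z}f-g$ then has at least $r$ real zeros, counted with
multiplicities. By Rolle's theorem, its derivative of order $r-1-k$ has at least $k+1$ zeros.
But this derivative is $e^{t\z}$ times a nonzero polynomial of degree at most $k$, a
contradiction.

Hence the signatures do not depend on $t$ or on the roots. Take roots $u_1>\ldots>u_r$ and the
basis $e^{-tu_i/2}\prod_{l<i}(\z-u_l)$. As $t\to\infty$, the Gram matrix tends to a diagonal
matrix whose $i$-th entry has the sign $(-1)^{i-1}$ of $\chi'(u_i)$.
\end{proof}

For $\chi=\z^m$ and $t=1$, we call this form the {\em model form} of size $m$. Its Gram matrix
in the monomial basis is $1/(m-1-j-j')!$, with zero entries for $j+j'\ge m$.

\begin{lemma}\label{l.HR}
Let $A$ be a graded algebra with a perfect pairing as in Section \ref{s.reminder}, filtered by
$F_k=A^0\oplus\ldots\oplus A^k$. An element $L\in A^1$ has the Hodge--Riemann property if and
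only if the form $\int e^Lfg$ is polarizing.
\end{lemma}
\begin{proof}
Suppose that the form is polarizing, and let $a\in A^k$ with $k\le d/2$. If $L^{d-2k}a=0$, then
$a$ is orthogonal to $F_k$, so $a=0$. If $L^{d-2k+1}a=0$, then $a\in V_k$, and the value of the
form at $(a,a)$ is $\int L^{d-2k}a^2/(d-2k)!$. This gives the Hodge--Riemann property.

Conversely, the Lefschetz decomposition writes $A$ as an orthogonal sum of strings
$a,La,\ldots,L^{d-2k}a$. On each string, the form is a model form multiplied by
$\int L^{d-2k}a^2$, and the filtration is shifted by $k$.
\end{proof}

Now assume that $b_k=b_{d-k}$, and that $\Ac$ carries a symmetric form $\langle\ ,\ \rangle$ with
$\langle F_i,F_j\rangle=0$ for $i+j<d$. Let $H$ be a self-adjoint operator such that
$HF_k\subset F_{k+1}$. It induces an operator $L$ of degree one on $\bigoplus F_k/F_{k-1}$. Put
$$B_t(f,g)=\langle e^{tH}f,g\rangle.$$
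We call $H$ {\em positive} if $B_t$ is polarizing for all $t>0$.

Fix a splitting $\Ac=\bigoplus\Ac^k$ of the filtration and a homogeneous basis. For $f\in\Ac^i$
and $g\in\Ac^j$, put $\widetilde B_t(f,g)=t^{i+j-d}B_t(f,g)$. This is an entire function of $t$,
because $\langle H^mf,g\rangle=0$ for $m<d-i-j$. Its value at zero is
$$\widetilde B_0(f,g)=\langle H^{d-i-j}f,g\rangle/(d-i-j)! \eqno(3)$$
if $i+j\le d$, and is zero otherwise. Finally, put
$$\Delta(t)=\prod_{k=0}^d|\det B_t|_{F_k}|,\qquad \kappa=\sum_k(k-d/2)^2b_k.$$

The next proof combines two classical ideas. Orthogonalization with respect to an exponentially
varying weight solves the Toda equation, as in \cite{Mo}. A nilpotent Higgs field is bounded by
means of the Ahlfors lemma, as in \cite{Si}. What matters for us is that the constant in the
bound is sharp.

\begin{prop}\label{p.estimate}
If $H$ is positive, then $(\log\Delta)''\ge-2\kappa/t^2$ for all $t>0$, and $\widetilde B_0$ is
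polarizing.
\end{prop}
\begin{proof}
First, we derive the Toda equation. Let $U=U(t)$ map each $\Ac^k$ onto $V_k(t)$ and induce the
identity on $F_k/F_{k-1}$. The matrix $h=U^TB_tU$ is block diagonal, with blocks $(-1)^kg_k$,
where $g=\bigoplus g_k$ is a Euclidean metric. Adjoints $^*$ and Hilbert--Schmidt norms are taken
with respect to $g$.

The operator $X=U^{-1}HU$ is self-adjoint for $h$ and raises degrees by at most one. Hence
$X=L+X_0-L^*$, where $X_0=X_0^*$ has degree zero. The operator $Y=U^{-1}U'$ strictly lowers
degrees, and
$$h^{-1}h'=h^{-1}Y^Th+X+Y.$$
Comparing degrees, we get $g^{-1}g'=X_0$ and $Y=L^*$. The degree zero part of $X'=[X,Y]$ is
therefore
$$X_0'=[L,L^*].$$
The trace of $[L,L^*]$ on $\Ac^0\oplus\ldots\oplus\Ac^k$ is $-\|L|_{\Ac^k}\|^2$. Summing over
$k$ gives
$$(\log\Delta)''=-\varphi,\qquad\text{where }\varphi=\|L\|^2.$$

Second, we show that $\varphi\le2\kappa/t^2$. We may assume that $L\ne0$. Since
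$(L^*)'=[L^*,X_0]$, we have
$$\varphi'=\tr(L^*[X_0,L]),\qquad \varphi''=\|[X_0,L]\|^2+\|[L,L^*]\|^2.$$
Let $\mu$ act on $\Ac^k$ as $k-d/2$. Then $\tr(\mu[L,L^*])=\varphi$ and $\|\mu\|^2=\kappa$. Two
applications of the Cauchy--Schwarz inequality give
$$(\log\varphi)''\ge\|[L,L^*]\|^2/\varphi\ge\varphi/\kappa.$$
For $a,\e>0$, the function $\psi=2\kappa a^2/\sin^2(a(t-\e))$ satisfies
$(\log\psi)''=\psi/\kappa$ on $(\e,\e+\pi/a)$, and tends to infinity at both ends. So
$\log(\varphi/\psi)$ has an interior maximum. There its second derivative is nonpositive, which
forces $\varphi\le\psi$ at the maximum, and hence on the whole interval. Letting $a,\e\to0$, we
get $\varphi\le2\kappa/t^2$.

Finally, $\Delta$ agrees for $t>0$ with an entire function. If this function vanishes to order
$\nu$ at zero, then $t^2\varphi\to\nu$, so $\nu\le2\kappa$. On the other hand, the symmetry of
the numbers $b_j$ gives $\sum_k\sum_{j\le k}(d-2j)b_j=2\kappa$. Therefore
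$$\Delta(t)=t^{2\kappa}\prod_k|\det\widetilde B_t|_{F_k}|.$$
It follows that $\widetilde B_0$ is nondegenerate on every $F_k$. Being a limit of polarizing
forms, it is polarizing.
\end{proof}

\begin{cor}\label{c.continuity}
Let $H_c$, $c\in[0,c_1]$, be a continuous family of operators as above. Suppose that there is
$T>0$ such that the corresponding forms $B_{t,c}$ are polarizing for all $t\ge T$ and all $c$.
If one of the operators $H_c$ is positive, then all of them are positive.
\end{cor}
\begin{proof}
If $H_c$ is positive, then $\widetilde B_{t,c}$ is polarizing on the compact interval
$0\le t\le T$ by Proposition \ref{p.estimate}. The same then holds for nearby $c$. So positivity
is an open condition.

Let $c^{(i)}\to c$, where all $H_{c^{(i)}}$ are positive, and fix $t\in(0,T)$. For each $c^{(i)}$,
Taylor's formula and Proposition \ref{p.estimate} give
$$\log\Delta(t)\ge\log\Delta(T)+(t-T)(\log\Delta)'(T)-\kappa(T-t)^2/t^2.$$
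The right-hand side has a finite limit, since $B_{T,c}$ is polarizing. Hence $B_{t,c}$ is
nondegenerate on every $F_k$, and so it is polarizing. Thus positivity is also closed.
\end{proof}

\section{Projective bundle ring of a convex multisection}\label{s.main}
We return to the notation of Sections \ref{s.reminder} and \ref{s.def}.

\begin{thm}\label{t.main}
Let $(u^1,\ldots,u^s)$ be a strictly convex collection of multisections on $\Sigma$. Then the
class $\z_1+\ldots+\z_s$ has the Hodge--Riemann property in the projective bundle ring $R$.
In particular, $\z$ has the Hodge--Riemann property in the ring {\rm(1)} of every ample tropical
vector bundle.
\end{thm}

\begin{remark}\label{r.cone}
Let $t_a>0$, and let $\ell$ be a piecewise linear function. The collection
$(t_1u^1+\ell,t_2u^2,\ldots,t_su^s)$ has the same ring as $(u^1,\ldots,u^s)$, with the same
functional up to a positive factor. So the theorem applies to the class $\sum t_a\z_a+\ell$
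whenever the new collection is strictly convex. These classes form the combinatorial ample cone.
\end{remark}

We first attach to $\Rc$ the data of Section \ref{s.Toda}. Call $\xi\in N$ {\em generic} if it
lies in the span of no wall, and distinct elements of each multiset $u^a(\s)$ take distinct
values at $\xi$. Fix a generic $\xi$. Evaluating polynomials at $\xi$ gives the algebra
$$\Ac=\Rc\otimes_{S,\xi}\R=\bigoplus_\s\bigotimes_a
\R[\z_a]\Big/\prod_i(\z_a-u^a_{\s,i}(\xi)).$$
The second equality holds since $\prod_{\rho\subset\s}x_\rho$ is supported on $\s$, and its
polynomial on $\s$ does not vanish at $\xi$.

Let $F_k$ be the image of the elements of degree at most $k$. As $\Rc$ is free over $S$, we have
$F_k/F_{k-1}=R^k$. Put $\langle f,g\rangle=(\int fg)(\xi)$. This form vanishes on
$F_i\times F_j$ for $i+j<d$. For $c\ge0$, let $H_c$ be the multiplication by
$\z_1+\ldots+\z_s+c\w$, and let $B_{t,c}$ be the corresponding forms. By (3), the form
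$\widetilde B_{0,c}$ is the form $\int e^{\z_1+\ldots+\z_s+c\w}fg$ on $R$. Note that $H_c$ is the
operator $H_0$ of the collection $(u^1+c\w,u^2,\ldots,u^s)$, which is again strictly convex.

A {\em component} is a tuple $p=(\s,v^1,\ldots,v^s)$, where $v^a\in M$ occurs in $u^a(\s)$. Let
$m_a$ be the multiplicity of $v^a$. Define the local piece and the {\em height} of $p$ by
$$S_p=S[\z_1,\ldots,\z_s]/\big((\z_a-v^a)^{m_a}\big)_a,\qquad H(p)=\sum_av^a(\xi).$$
Then $\Rc$ embeds in $\bigoplus_pS_p$, and $\Ac=\bigoplus_p\Ac_p$ with
$\Ac_p=S_p\otimes_{S,\xi}\R$. Put
$$\Phi_a=\prod_{u^a_{\s,i}(\xi)>v^a(\xi)}(\z_a-u^a_{\s,i}),\qquad
E_p=\prod_a\Phi_a\cdot\prod_{\rho\subset\s,\ (x_\rho)_\s(\xi)<0}(x_\rho)_\s,$$
and let $i_p=\deg E_p$.

The next lemma is where convexity of the multisections enters. Its last step is the counting
argument of Guillemin and Zara \cite{GZ}.

\begin{lemma}\label{l.triangular}
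For every component $p$, there is $\tau_p\in\Rc$ of degree $i_p$ that equals $E_p$ in $S_p$, and
vanishes in $S_q$ for all $q\ne p$ with $H(q)\ge H(p)$.
\end{lemma}
\begin{proof}
We claim that if $f\in\Rc$ vanishes at all components higher than $p$, then its image in $S_p$
lies in $E_pS_p$. Represent $f$ by a polynomial in the $\z_a$ with coefficients in $\Pc$. Let
$I_a$ be the set of those $i$ for which $u^a_{\s,i}(\xi)\ge v^a(\xi)$, and put
$$\Psi_a=\prod_{i\in I_a}(\z_a-u^a_{\s,i})=\Phi_a\cdot(\z_a-v^a)^{m_a},\qquad
Q=S[\z_1,\ldots,\z_s]/(\Psi_1,\ldots,\Psi_s).$$
All these polynomials are monic. So the multiplication by $\Phi=\prod\Phi_a$ embeds $S_p$ in $Q$
as a direct summand of $S$-modules. Its image consists of the elements that vanish at all
components of $Q$ other than $p$, as one sees over the fraction field of $S$. These other
components are higher than $p$. Hence $f_\s=\Phi g$ in $Q$ for a unique $g\in S_p$.

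Let $\l=(x_\rho)_\s$ satisfy $\l(\xi)<0$. Let $\s'$ be the neighbor of $\s$ across the wall
$\l=0$, with numberings as in the definition of strict convexity. For any choice of
$i_a\in I_a$ we have
$$\sum_au^a_{\s',i_a}(\xi)=\sum_au^a_{\s,i_a}(\xi)-\Big(\sum_a\beta^a_{i_a}\Big)\l(\xi)>H(p).$$
Therefore $f_{\s'}$ lies in the ideal generated by the polynomials
$\Psi'_a=\prod_{i\in I_a}(\z_a-u^a_{\s',i})$. Modulo $\l$, we have $f_{\s'}\equiv f_\s$ and
$\Psi_a'\equiv\Psi_a$. So $f_\s$ vanishes in $Q/\l Q$, that is, $g\in\l S_p$. The linear forms
$\l$ in question are pairwise non-proportional, and $S_p$ is free over $S$. Thus $g$ is divisible
by their product, which proves the claim.

Now filter $\Rc$ by the submodules $W_h$ of elements that vanish at all components of height
greater than $h$. By the claim, the successive quotients embed in the modules
$\bigoplus_{H(p)=h}E_pS_p$. Write $[m]=1+z+\ldots+z^{m-1}$. The sum of the Hilbert series of
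these modules is the Hilbert series of $S$ multiplied by
$$\sum_pz^{i_p}\prod_a[m_a]=\sum_\s z^{\ind\s}\prod_a[r_a].$$
By (F1), this product is the Hilbert series of $\Rc$. So all the embeddings are surjective, and
we take for $\tau_p$ a homogeneous preimage of $E_p$.
\end{proof}

\begin{lemma}\label{l.large}
For every $c_1\ge0$, there is $T$ such that $B_{t,c}$ is polarizing for all $t\ge T$ and
$c\in[0,c_1]$.
\end{lemma}
\begin{proof}
By compactness, it suffices to find $T$ for all $c$ near a given value. After adding a multiple
of $\w$ to $u^1$, we may assume that this value is zero, and allow $c$ of either sign.

Put $\e_a=\z_a-v^a$. The elements $\tau_p\e^j$ with $0\le j_a<m_a$ form a basis of $\Ac$, by
Lemma \ref{l.triangular} and because $E_p$ is invertible in $\Ac_p$. Those of degree at most $k$
form a basis of $F_k$, by the count in the proof of that lemma.

On $\Ac_p$, the operator $H_c$ is $H_c(p)+\sum\e_a$, where $H_c(p)=H(p)+c\,\w_\s(\xi)$. Multiply
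$\tau_p\e^j$ by
$$e^{-tH_c(p)/2}\prod_at^{\,j_a-(m_a-1)/2}.$$
The form $B_{t,c}$ is a sum over components $q$. Consider the contribution of $q$ to the pairing
of two basis vectors attached to $p$ and $p'$. Unless $q=p=p'$, it is either zero, or we have
$H(q)<(H(p)+H(p'))/2$. This strict inequality persists for $H_c$ with small $|c|$. So such
contributions tend to zero exponentially as $t\to\infty$, uniformly in $c$.

For $q=p=p'$, the contribution is the coefficient of $\prod\e_a^{m_a-1-j_a-j'_a}$ in
$e^{t\sum\e_a}\phi(\e)$, divided by $\prod t^{m_a-1-j_a-j'_a}$. Here
$$\phi=\frac{E_p^2}{e_\s\prod_a\prod_{u^a_{\s,i}\ne v^a}(\z_a-u^a_{\s,i})}$$
is evaluated at $\xi$, and $\phi(0)$ has the sign $(-1)^{i_p}$. So the block attached to $p$
tends to $\phi(0)$ times the tensor product of the model forms of sizes $m_a$, with the
filtration shifted by $i_p$. The limit form is polarizing.
\end{proof}

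\begin{proof}[Proof of Theorem \ref{t.main}]
We prove by induction on $n$ that $H_0$ is positive, for all fans, all strictly convex
collections and all generic $\xi$. The theorem then follows from Proposition \ref{p.estimate}
and Lemma \ref{l.HR}. For $n=0$, the form $B_{t,0}$ is a positive multiple of a tensor product of
the forms from Lemma \ref{l.fiber}. Let $n>0$. By Lemma \ref{l.large} and
Corollary \ref{c.continuity}, it is enough to find one $c\ge0$ for which $H_c$ is positive.

First, we show that if $B_{t,c}$ is polarizing, then so is $B_{t,c'}$ for every $c'>c$. This is a
version of the restriction to facets used in \cite{McM,Ti}. Suppose that $c'$ is the first value
where the property fails. Let $k$ be minimal such that $B=B_{t,c'}$ is degenerate on $F_k$, and
let $f\ne0$ lie in its radical on $F_k$.

By (2), the form $B(x_\rho\cdot,\cdot)$ is the pull-back of the analogous form on the star
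$\Sigma_\rho$. The latter is polarizing by induction. The element $f|_\rho$ lies in the $k$-th
step of the filtration. It is orthogonal to the $(k-1)$-st step, since restriction is surjective
and $x_\rho F_{k-1}\subset F_k$. Hence $(-1)^kB(x_\rho f,f)\ge0$, with equality only if
$f|_\rho=0$. Every maximal cone contains a ray, so
$$(-1)^k\frac{\partial}{\partial c}\Big|_{c=c'}B_{t,c}(f,f)=
t\sum_\rho a_\rho(-1)^kB(x_\rho f,f)>0.$$
Let $f_c$ be the $B_{t,c}$-orthogonal projection of $f$ to $F_k\cap F_{k-1}^\perp$. It depends
smoothly on $c$ near $c'$, and $f_{c'}=f$. The function $(-1)^kB_{t,c}(f_c,f_c)$ vanishes at
$c'$. Since $f$ lies in the radical, its derivative at $c'$ is the positive number above. So this
function is negative just before $c'$, which contradicts the choice of $c'$.

Second, we show that $\widetilde B_{0,c}$ is polarizing for large $c$. Take the basis of $R$
formed by the products $\alpha\z^j$, where $\alpha$ runs through a homogeneous basis of $A$.
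Multiply $\alpha\z^j$ by $c^{\deg\alpha-n/2}$. The Gram entries become
$$c^{\deg\alpha+\deg\alpha'-n}\int_\Sigma\alpha\alpha'e^{c\w}\,
\pi_*\big(e^{\z_1+\ldots+\z_s}\z^{j+j'}\big).$$
As $c\to\infty$, only the degree zero part of $\pi_*(\ldots)$ survives. So the limit is the
tensor product of the form $\int_\Sigma e^\w\alpha\alpha'$ and of the model forms of sizes $r_a$.
It is polarizing by (F3) and Lemma \ref{l.HR}. Fix $c_0$ for which $\widetilde B_{0,c_0}$ is
polarizing. By continuity and Lemma \ref{l.large}, there are $0<\delta<T$ such that $B_{t,c_0}$
is polarizing for all $t>0$ outside $[\delta,T]$.

Third, we show that for each fixed $t>0$ the form $B_{t,c}$ is polarizing for large $c$. Apply
Lemma \ref{l.triangular} to the rank one multisection $\w$. We get elements $\tau_\s\in\Pc$ of
degrees $\ind\s$. Take the basis $\tau_\s\z^j$ of $\Ac$, and multiply it by
$e^{-tc\,\w_\s(\xi)/2}$. As $c\to\infty$, the Gram matrix tends to a block diagonal matrix, as in
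Lemma \ref{l.large}. The block of $\s$ is a tensor product of the forms from
Lemma \ref{l.fiber}, multiplied by a number of sign $(-1)^{\ind\s}$, with the filtration shifted
by $\ind\s$. So the limit is polarizing.

Finally, being polarizing is an open condition. By the third step, the first step and the
compactness of $[\delta,T]$, there is $c_1\ge c_0$ such that $B_{t,c_1}$ is polarizing for all
$t\in[\delta,T]$. By the first two steps, it is also polarizing for all other $t>0$. Thus
$H_{c_1}$ is positive.
\end{proof}

\begin{example}
In Example \ref{e.twisted}, we have
$$g^2=x_0^2+x_1^2+x_2^2+2x_1x_2+2x_2x_0-2x_0x_1.$$
All $x_i$ have the same class $h$ in $A$. With $y=\z-bh$, we get
$R=\R[h,y]/(h^3,\,y^2-5h^2)$ and $\int h^2y=1$. The form $\int\z\alpha\alpha'$ on $R^1$ has the
matrix $\left(\begin{smallmatrix}1&b\\ b&5\end{smallmatrix}\right)$ in the basis $h,y$. For
$b>3$ it has one positive and one negative eigenvalue, as the theorem predicts. For $b=\sqrt5$
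the hard Lefschetz theorem fails, although the volume $\int\z^3=3b^2+5$ is positive.
\end{example}

\section{Applications to algebraic cycles and Chern numbers}\label{s.applications}
\subsection{The standard conjecture of Hodge type}
\begin{cor}
Let $E_1,\ldots,E_s$ be toric vector bundles on a smooth projective toric variety $X$ over an
algebraically closed field of any characteristic. Then
$Y=\P(E_1)\times_X\ldots\times_X\P(E_s)$ satisfies the standard conjecture of Hodge type for
every ample class.
\end{cor}
\begin{proof}
The real Chow ring of $Y$ is $R$. Its intersection pairing is perfect, so rational, homological
and numerical equivalence agree. An ample class has the form $\sum t_a\z_a+\ell$ with $t_a>0$.
Split the bundles equivariantly on an invariant curve. A choice of one summand in each bundle
gives a section of $Y$ over this curve. The degree of our class on that section is positive, and
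it is the corresponding sum of bends for the collection of Remark \ref{r.cone}. So this
collection is strictly convex, and Theorem \ref{t.main} applies.
\end{proof}

\subsection{Inequalities for Chern and Segre numbers}
The argument of Bloch and Gieseker \cite{BG} now carries over to multisections.

\begin{cor}
Let $u$ be a strictly convex multisection of rank $r$, and let $n\ge1$.

{\rm(a)} If $r\ge n$, then $\int_\Sigma c_n(u)>0$.

{\rm(b)} If $n=r+2k$, then the form $\int_\Sigma\alpha\alpha'c_r(u)$ on $A^k$ is nondegenerate,
and has the same signature as the form $\int_\Sigma\alpha\alpha'\w^r$.
\end{cor}
\begin{proof}
Put $\gamma_m=\z^{m-1}-c_1\z^{m-2}+\ldots+(-1)^{m-1}c_{m-1}$. In case (a), if $c_n=0$ in $A$,
then the nonzero class $\gamma_n\in R^{n-1}$ is killed by $\z^{r-n+1}$. In case (b), if
$\alpha\ne0$ and $\alpha c_r=0$, then the nonzero class $\alpha\gamma_r\in R^{k+r-1}$ is killed
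by $\z$. Both conclusions contradict Theorem \ref{t.main}.

The same applies to $u+c\w$ for all $c\ge0$. So the sign in (a) and the signature in (b) do not
depend on $c$. It remains to note that $c^{-j}c_j(u+c\w)\to\binom rj\w^j$ as $c\to\infty$.
\end{proof}

Let $h_i(u)\in\Pc$ be the complete symmetric function of degree $i$ in the branches of $u$. For
multisections of rank one, the next statement is the Alexandrov--Fenchel inequality for two
polytopes.

\begin{cor}
If $u$ and $v$ are convex multisections, then the numbers $m_i=\int_\Sigma h_i(u)h_{n-i}(v)$ are
nonnegative and satisfy $m_i^2\ge m_{i-1}m_{i+1}$ for $0<i<n$.
\end{cor}
\begin{proof}
Consider the ring $R$ of the collection $(u,v)$. By Remark \ref{r.cone}, all classes
$t_1\z_1+t_2\z_2+c\w$ with $t_1,t_2,c>0$ have the Hodge--Riemann property. By Cattani's theorem
\cite{C}, the Hodge--Riemann property on such a convex cone implies its mixed version. In
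degrees zero and one, it says that for $L_1,\ldots,L_d$ in the cone we have
$\int L_1\cdots L_d>0$, and that the form $\int\alpha\alpha'L_3\cdots L_d$ on $R^1$ has exactly
one positive eigenvalue. Hence
$$\Big(\int L_1L_2L_3\cdots L_d\Big)^2\ge\int L_1^2L_3\cdots L_d\ \cdot\int L_2^2L_3\cdots L_d.$$
The weak inequalities pass to the closure of the cone, which contains $\z_1$ and $\z_2$. It
remains to use the formula $m_i=\int\z_1^{r_1-1+i}\z_2^{r_2-1+n-i}$.
\end{proof}

\end{document}
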